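\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmdef}[thm]{Theorem and Definition}
\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}
\def\ind{\mathrm{ind}}
\def\Irr{\mathrm{Irr}}
\def\bU{\bar U}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}

\begin{document}
\title{Representations of $p$-adic covering groups over $\Z[1/p]$: cuspidal types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite central extension of a reductive group over a non-archimedean local field of residual characteristic $p$. Its degree may be divisible by $p$. Let $R$ be any commutative ring in which $p$ is invertible. We prove that every cuspidal $R$-representation of $G$, irreducible or not, is canonically a finite direct sum of compactly induced representations, and that weakly intertwined irreducible types are conjugate. The same construction computes Jacquet modules, and gives the second adjointness theorem for $G$ over $R$.
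\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $F$ be a non-archimedean local field of residual characteristic $p$, and $\mathbf G$ a connected reductive $F$-group. A \textbf{covering group} is a topological central extension
$$1\to\Gamma\to G\to\mathbf G(F)\to1$$
with $\Gamma$ finite. We call it \textbf{linear} if $\Gamma=1$, and \textbf{wild} if $p$ divides $|\Gamma|$. Throughout, $R$ is a commutative ring in which $p$ is invertible, and representations are smooth.

The theory of types looks for a list of representations of open, compact modulo centre subgroups with two properties. \textbf{Exhaustion} says that every irreducible cuspidal representation is compactly induced from a member of the list. \textbf{Unicity} says that this member is determined up to conjugacy. Building on the complex theory of Bushnell and Kutzko \cite{BK}, Cui \cite{Cui} proved both properties for the Levi subgroups of $\mathrm{SL}_n(F)$, over an algebraically closed field of characteristic $\ell\neq p$. Her unicity theorem has a strong form, suited to the failure of semisimplicity: weakly intertwined types are conjugate.

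Henniart and Vign\'eras \cite{HV} extended this case, and the other cases known at the time, to all fields of characteristic different from $p$. An argument on trees gives exhaustion in rank one \cite{We,JW}. Very recently, exhaustion and unicity were obtained for the complex representations of every linear $G$, together with types for all Bernstein components \cite{A,B,C}. For non-linear groups of higher rank, the results known to us concern tame covers, for instance in depth zero \cite{HW} and for $\mathrm{GL}_n$ \cite{Zou}. A wild cover need not split over the pro-$p$ radical of a parahoric subgroup, so the usual constructions from characters of Moy--Prasad groups do not apply to it.

In this article we treat all covering groups, wild ones included. We also replace irreducible representations over a field by the whole cuspidal category over a ring.

\subsection{Main results}
\begin{defn}
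An $R$-representation $V$ of $G$ is \textbf{cuspidal} if its module of coinvariants $V_U$ is zero for the unipotent radical $U$ of every proper parabolic subgroup.
\end{defn}

Let $X$ be the reduced Bruhat--Tits building. For $x\in X$, let $G_x$ be its stabiliser in $G$, and $K_x$ the maximal compact subgroup of $G_x$. Let $G_{x,r}$, $r>0$, be the pro-$p$ groups lying over the Moy--Prasad groups, and put $N_x=G_{x,0+}$.

A geodesic ray from $x$ determines a unipotent radical $U$. An irreducible complex representation $\rho$ of $N_x$ is \textbf{balanced} if the following holds for every $r>0$: whenever a ray satisfies $\rho^{U\cap G_{x,r}}\neq0$, so does some ray leaving $x$ in an opposite direction. The projector $e_x$ onto the balanced representations is defined over $\Z[1/p]$, so it acts on every $R$-representation of $N_x$.

\begin{thmdef}[Exhaustion property]\label{exh}
Let $H$ be $K_x$ or $G_x$, and $W$ an $R$-representation of $H$. We call $(H,W)$ a \textbf{cuspidal $R$-type at $x$} if $e_xW=W$, and $W^{U\cap G_x}=0$ for the unipotent radical $U$ of every proper parabolic subgroup. We call it \textbf{extended} if $H=G_x$.

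There is a finite set $X_0\subset X$, depending neither on $R$ nor on the cover, with the following properties.
\begin{itemize}
\item Every cuspidal $R$-representation $V$ of $G$ satisfies
$$V=\bigoplus_{x\in X}e_xV\cong\bigoplus_{x\in X_0}\ind_{G_x}^G(e_xV).$$
\item The functor $(W_x)\mapsto\bigoplus_{x\in X_0}\ind_{G_x}^GW_x$ is an equivalence from the product of the categories of extended cuspidal $R$-types at the points of $X_0$ to the category of cuspidal $R$-representations of $G$.
\item In particular, the irreducible cuspidal $R$-representations are exactly the compact inductions of the irreducible extended cuspidal $R$-types.
\end{itemize}
\end{thmdef}

\begin{thmdef}[Unicity property]\label{uni}
Let $(H_1,W_1)$ and $(H_2,W_2)$ be irreducible cuspidal $R$-types at $x_1$ and $x_2$, with $H_i=K_{x_i}$ for both $i$ or $H_i=G_{x_i}$ for both $i$. Following \cite{Cui}, they are \textbf{weakly intertwined} if $W_1$ is a subquotient of $(\ind_{H_2}^GW_2)|_{H_1}$.
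\begin{itemize}
\item Weakly intertwined types are conjugate in $G$.
\item Let $V$ be irreducible and cuspidal. The pairs $(x,\rho)$, with $\rho$ an irreducible $N_x$-subrepresentation of $e_xV$ taken up to isomorphism, are all conjugate in $G$.
\end{itemize}
\end{thmdef}

The second assertion is the analogue of the unicity of simple characters in \cite{Cui}. Our types are characterised by conditions on fixed vectors. We do not parametrise them by strata, as is done there for $\mathrm{SL}_n(F)$.

The projectors $e_x$ also control non-cuspidal representations.

\begin{thm}\label{jac}
Let $P=MU$ be a proper parabolic subgroup of $G$, with opposite $M\bU$, and let $\delta(m)=|\det(\mathrm{Ad}\,m|\mathrm{Lie}\,U)|$. Let $V$ be any $R$-representation of $G$.
\begin{enumerate}
\item For each point $y$ of the reduced building of $M$, with projector $e_y^M$, there is $z\in X$, independent of $V$, such that $V\to V_U$ induces an isomorphism $(e_zV)^{U\cap N_z}\cong e^M_y(V_U)$.
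\item For every $R$-representation $W$ of $M$ there is a natural isomorphism
$$\Hom_G(\Ind_P^G(\delta W),V)\cong\Hom_M(W,V_{\bU}),$$
where induction is not normalised.
\end{enumerate}
\end{thm}

Part 2 is second adjointness, due to Bernstein over $\mathbb C$ \cite{Be}. For linear groups over $\Z[1/p]$, Dat \cite{Dat} proved it in many cases, and Dat, Helm, Kurinczuk and Moss \cite{DHKM} proved it in general using the work of Fargues and Scholze. The proof below uses only Bruhat--Tits theory and representations of finite $p$-groups, which is why it applies to covers.

\subsection{The structure of the article}
In Section \ref{S2} we show that balance is compatible with Levi subgroups, and that every representation is spanned by its balanced vectors. In Section \ref{S3} we compute the products $e_xe_y$ and deduce the first part of Theorem \ref{jac}. The remaining statements are proved in Section \ref{S4}.

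Several ideas are borrowed. Our conditions on fixed vectors, and the idea of producing a Jacquet module by crossing panels, are modelled on \cite{A,B,C}. We use no result of these papers. Lemma \ref{iw} belongs to the theory of parahoric induction \cite{Dat,CMO}, and Lemma \ref{sph} is a form of results of Serre \cite{Se}. Proposition \ref{exist} follows the descent of Moy and Prasad \cite{MP}. The last identity in Proposition \ref{rig} is a consistency condition in the sense of \cite{MS}. The expansion along cosets in Proposition \ref{inj} is inspired by \cite{HL}. The use of completions in Section \ref{S42} follows \cite{Be,Dat}.

\section{Balanced representations}\label{S2}

\subsection{Notation}
The group $G$ acts on $X$ with a compact fundamental domain. The groups $G_x$ are open. They are compact modulo the centre, because the $|\Gamma|$-th power of a lift of a central element is central.

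Parabolic and Levi subgroups of $G$ are inverse images of those of $\mathbf G(F)$. Unipotent radicals have canonical continuous liftings, compatible with inclusions and with conjugation \cite[Appendix I]{MW}. We thus view them, and the affine root groups $U_\alpha$, as subgroups of $G$.

We form the Moy--Prasad groups of $\mathbf G(F)$ with an admissible filtration on tori, for instance the minimal congruent one \cite{Yu}, \cite[Chapters 7 and 13]{KP}. For $r>0$, the group $G_{x,r}$ is the unique Sylow pro-$p$ subgroup of the inverse image of $\mathbf G(F)_{x,r}$. It always contains the $p$-part of $\Gamma$. For a unipotent radical $U$ we put $U_{x,r}=U\cap G_{x,r}$ and $U_{x,0}=U\cap G_x$.

A \textbf{line} is a set $x+\mathbb R\lambda$ in an apartment $A$, with $\lambda\ne0$. The roots positive on $\lambda$ define a unipotent radical $U_\lambda\neq1$, and those vanishing on $\lambda$ define a Levi subgroup $M_\lambda$. When a line is fixed we write
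$$U=U_\lambda,\qquad\bU=U_{-\lambda},\qquad M=M_\lambda,\qquad X_\lambda=M\cdot A.$$
The space $X_\lambda$ is the product of the reduced building of $M$ and a Euclidean space. The groups $M_r=M\cap G_{x,r}$ form the corresponding filtration of $M$, and do not change when $x$ moves on the line.

We use the following standard facts \cite{KP}.
\begin{enumerate}
\item[(F1)] The $G_{x,r}$ are open and $gG_{x,r}g^{-1}=G_{gx,r}$. They decrease with $r$, with discrete jumps, and $G_{x,r}=G_{x,r-\eps}$ for small $\eps$. We have $[N_x,G_{x,r}]\subset G_{x,r+}$.
\item[(F2)] For $x\in A$, the group $G_{x,r}$ is generated by the $U_\alpha$ with $\alpha(x)\ge r$ and by a subgroup $Z_r$, independent of $x$, of the minimal Levi subgroup attached to $A$. Its elements factor uniquely along $Z_r$ and the root groups of the non-divisible roots. Hence $G_{x,r}=\bU_{x,r}M_rU_{x,r}$, and $G_{x,r}/G_{x,r+}$ is the direct sum of the images of these factors. The group $U_{x,0}$ is generated by the $U_\alpha\subset U$ with $\alpha(x)\geq0$, and fixes $x+\mathbb R_{\ge0}\lambda$.
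\item[(F3)] The space $\Sigma_x$ of directions at $x$ is CAT(1), and any two directions lie in an apartment through $x$. Two directions are \textbf{opposite} if their angle is $\pi$. The group $N_x$ fixes every facet whose closure contains $x$. The apartments containing the direction $[\lambda]$ are the images of $A$ under $N_xU_{x,0}(M\cap G_x)$. In particular the $N_x$-conjugacy class of $U_\lambda$ depends only on $[\lambda]$, and $U_{x,0}/U_{x,0+}$ permutes the opposites of $[\lambda]$ simply transitively.
\end{enumerate}
By (F2), for fixed $r\geq 0$ and $y=x+\eps\lambda$ with $\eps>0$ small,
\begin{equation}\label{move}
N_y=N_xU_{x,0},\quad G_{y,r+}=G_{x,r+}U_{x,r},\quad G_{y,r}=G_{x,r+}M_rU_{x,r}\ \ (r>0).
\end{equation}

\paragraph{Cells.} In each apartment, consider the zero sets of the non-constant functions $\alpha$ and $\alpha-\beta$, where $\alpha,\beta$ are affine roots. These hyperplanes form a locally finite family. They cut $X$ into relatively open \textbf{cells}, which refine the facets and are permuted by $G$ with finitely many orbits. Let $X_0$ be a set of representatives of the orbits of cells of dimension $0$.

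A point $y$ of a line is \textbf{generic} if each of these hyperplanes through $y$ contains the line. The non-generic points of a line form a discrete set. Every $y\neq x$ close enough to $x$ is generic on a line through $x$ and $y$. At a generic point we have $U_{y,0}=U_{y,0+}$ and $\bU_{y,0}=\bU_{y,0+}$, so each of $[\pm\lambda]$ is the only opposite of the other. Moreover $U_{y,r}$ and $\bU_{y,r}$ never jump at the same $r$.

\paragraph{Coefficients.} For a pro-$p$ group $K$, we write $\Irr(K)$ for the set of its irreducible complex representations, and $e_K$ for averaging over $K$. Let $\Lambda\subset\mathbb C$ be generated over $\Z[1/p]$ by the roots of unity of $p$-power order. Finite $p$-groups are monomial, so their group rings over $\Lambda$ are products of matrix rings, indexed by the irreducible complex representations. Thus a smooth $\Lambda[K]$-module is the direct sum of its isotypic components for $\rho\in\Irr(K)$, and they restrict to subgroups as they do over $\mathbb C$. We write $e_\rho$, or $e_\Omega$ for a set $\Omega$, for the projectors.

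Propositions \ref{exist}, \ref{rig}, \ref{inj} and Theorem \ref{bij} concern only the underlying $\Z[1/p]$-modules, and $\Lambda$ is free over $\Z[1/p]$. In their proofs we may therefore assume $R=\Lambda$, and we do so.

\subsection{Groups with an Iwahori decomposition}
Fix a line. An open pro-$p$ subgroup $K$ is \textbf{decomposed} if $K=(K\cap\bU)(K\cap M)(K\cap U)$. For a representation $\rho$ of $K$ we abbreviate $\rho^{K\cap U}$ to $\rho^U$. For $\Omega\subset\Irr(K)$, we write $\Omega^U\neq0$ if $\rho^U\neq0$ for some $\rho\in\Omega$.

\begin{lem}\label{iw}
Let $K$ be decomposed. For $\sigma\in\Irr(K\cap M)$ there is a unique $i(\sigma)=i_K(\sigma)\in\Irr(K)$ with $i(\sigma)^U\cong\sigma\cong i(\sigma)^{\bU}$. Every $\rho\in\Irr(K)$ with $\rho^U\ne0$ and $\rho^{\bU}\ne0$ is of this form.

If only such representations occur in a $\Lambda[K]$-module $V$, then $V^U$ generates $V$, and $e_{K\cap U}:V^{\bU}\to V^U$ is bijective.
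\end{lem}
\begin{proof}
There is only one double coset of $K\cap M\bU$ and $K\cap MU$ in $K$. Mackey's formula gives, for $\sigma,\sigma'\in\Irr(K\cap M)$,
$$\sum_{\rho\in\Irr(K)}\dim\Hom(\sigma,\rho^U)\cdot\dim\Hom(\sigma',\rho^{\bU})=\dim\Hom(\sigma,\sigma').$$
This proves the first two assertions.

For the last one we may take for $V$ a free $\Lambda$-model of $i(\sigma)$. Then $\Lambda[K]$ maps onto $\mathrm{End}_\Lambda(V)$, so each of the non-zero direct summands $V^U$ and $V^{\bU}$ generates $V$. Hence $V$ is spanned by $(K\cap U)V^{\bU}$, and $e_{K\cap U}$ maps $V^{\bU}$ onto $V^U$. These are projective modules of equal rank, so the map is bijective.
\end{proof}

If $K'\subset K$ are open normal subgroups of $\hat K$, the constituents of the restriction to $K'$ of a $\hat K$-orbit in $\Irr(K)$ form one $\hat K$-orbit. We call it the \textbf{restriction} of the orbit.

\begin{lem}\label{orb}
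Let $K'\subset K\subset\hat K$ be decomposed, with $K'$ and $K$ normal in $\hat K$.
\begin{enumerate}
\item Let $\Omega\subset\Irr(K)$ be a $\hat K$-orbit with $\Omega^U\neq0$ and $\Omega^{\bU}\neq0$. If $\rho\in\Omega$ and $\rho^U\ne0$, then $\rho^U$ is irreducible and $i(\rho^U)\in\Omega$. These $\rho^U$ form one orbit under $\hat K\cap M$. The same holds for $\bU$.
\item If $\sigma'\in\Irr(K'\cap M)$ occurs in $\sigma\in\Irr(K\cap M)$, the orbit of $i_K(\sigma)$ restricts to the orbit of $i_{K'}(\sigma')$.
\end{enumerate}
\end{lem}
\begin{proof}
An element $u\in\hat K\cap U$ normalises $K\cap MU$ and acts trivially on its quotient $K\cap M$. So $(u\rho)^U\cong\rho^U$, and similarly for $\bU$.

Suppose that $\rho^U\neq0$ and $(g\rho)^{\bU}\ne0$, and write $g=\bar umu$ in $\hat K$. Then $u\rho$ has both kinds of fixed vectors. By Lemma \ref{iw}, $\rho^U$ is irreducible and $u\rho=i(\rho^U)$. Also $(g\rho)^{\bU}\cong m(\rho^U)$. Fixing $g\rho$ and varying $\rho$ completes Part 1.

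In Part 2, the restricted orbit has $\bU$-fixed vectors, and one of its members has $\sigma'$ in its $U$-fixed vectors. So Part 1 applies.
\end{proof}

\subsection{Convex sets of directions}
A subset $D\subset\Sigma_x$ is \textbf{convex} if it contains the arc between any two of its points which are not opposite. It is \textbf{opposable} if each of its points has an opposite in $D$. The empty set has both properties.

Fix a line through $x$, and let $\Sigma_x^M$ be the set of directions at $x$ in $X_\lambda$. A \textbf{meridian} is a half circle from $[\lambda]$ to $[-\lambda]$ in an apartment of $X_\lambda$ through $x$. Any two meridians lie in such an apartment. If they make an angle $\pi$ at $[\lambda]$, they form a great circle and we call them opposite.

Every arc issuing from $[\lambda]$ begins along a meridian. This follows from (F3), since $N_xU_{x,0}$ fixes the points of a meridian near $[\lambda]$. A convex set containing $[\pm\lambda]$ and an interior point of a meridian contains that meridian.

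\begin{lem}\label{sph}
Let $D\subset\Sigma_x$ be convex.
\begin{enumerate}
\item If $[\pm\lambda]\in D$, then $D$ is opposable if and only if $D\cap\Sigma^M_x$ is opposable.
\item If $D$ is opposable, two distinct non-opposite points of $D$ lie on a great circle of an apartment, contained in $D$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $D$ is opposable and contains a meridian. Choose $\zeta\neq[\lambda]$ on it, so near $[\lambda]$ that every apartment containing $\zeta$ contains $[\lambda]$. Let $\zeta'\in D$ be opposite to $\zeta$. In an apartment containing $\zeta$ and $\zeta'$, we see that the arc from $[\lambda]$ to $\zeta'$ has length less than $\pi$, and makes an angle $\pi$ with the given meridian. So $D$ contains an opposite meridian. It follows that $D\cap\Sigma_x^M$ is opposable.

Conversely, suppose that $D\cap\Sigma_x^M$ is opposable. Let $\eta\in D$ be neither equal nor opposite to $[\lambda]$. The arc from $[\lambda]$ to $\eta$ begins along a meridian contained in $D$. An interior point of this meridian has an opposite in $D\cap\Sigma^M_x$, so $D$ contains an opposite meridian. Go from $\eta$ to $[\lambda]$, and continue along the latter meridian. This path is a local geodesic, hence a geodesic up to length $\pi$. So it reaches an opposite of $\eta$ inside $D$. This proves Part 1.

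For Part 2, let $\xi,\eta$ be the two points. Apply the preceding argument to a line given by $\eta$ and an opposite in $D$. It extends the arc from $\xi$ to $\eta$, inside $D$, to a geodesic ending at an opposite $\xi'$ of $\xi$. For a line given by $\xi$ and $\xi'$, this geodesic begins along a meridian and therefore equals it. The first paragraph completes it to a great circle in $D$.
\end{proof}

\subsection{Balance and Levi subgroups}
\begin{defn}
An \textbf{orbit of level $r>0$ at $x$} is an $N_x$-orbit $\Omega\subset\Irr(G_{x,r})$. For $s\ge r$, its restrictions to $G_{x,s}$ and $G_{x,s+}$ are denoted by $\Omega_s$ and $\Omega_{s+}$. Put
$$D(\Omega)=\{[\lambda]\in\Sigma_x:\Omega^{U_\lambda}\neq0\}.$$
We say that $\Omega$ and its members are \textbf{balanced at $x$} if $D(\Omega_s)$ is opposable for every $s\ge r$.
\end{defn}

The set $D(\Omega)$ is well defined by (F3). The definition applies to $G_{x,r+}=G_{x,r+\eps}$, and for $N_x$ it is that of the introduction. Balance is preserved by $G_x$ and by restriction. Since the liftings are continuous, $D(\Omega_s)=\Sigma_x$ for large $s$. So we may argue by descending induction over finitely many jumps.

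Given a line through $x$ and $\sigma\in\Irr(M_r)$, we define $D^M(\sigma)\subset\Sigma_x^M$ and balance in the same way. We use the $M_{0+}$-orbit of $\sigma$, and the groups $U_\nu\cap M$ for $[\nu]\in\Sigma_x^M$. These groups depend only on the component of $\nu$ in the reduced building of $M$. So this is balance for the covering group $M$, and it does not change when $x$ moves on the line.

\begin{prop}\label{conv}
Let $\Omega$ have level $r$ at $x$. If $\Omega_{r+}$ is balanced, then $D(\Omega)$ is convex.
\end{prop}
\begin{proof}
By induction $D(\Omega_{r+})$ is convex. It is opposable and contains $D(\Omega)$. Let $[\lambda],[\nu]\in D(\Omega)$ be distinct and not opposite. By Lemma \ref{sph} we may suppose that $\lambda,\nu$ span a plane $\Pi$ in one apartment, all of whose directions lie in $D(\Omega_{r+})$.

The roots not vanishing on $\Pi$ cut it into open sectors. Take $\mu_0$ in one of them. By Lemma \ref{orb} for the line of $\mu_0$, the orbit $\Omega_{r+}$ contains some $i(\sigma')$. Choose $\sigma\in\Irr(M_{\mu_0}\cap G_{x,r})$ containing $\sigma'$, and put $\rho_0=i(\sigma)$. Its orbit restricts to $\Omega_{r+}$.

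We claim that $\rho_0^{U_\mu}\neq0$ for all non-zero $\mu\in\Pi$. Suppose this holds for $\pm\mu$, with $\mu$ in an open sector. Let $\omega$ span a boundary ray of the sector, and let $\mu'$ lie in the sector on the other side. Then
$$U_{\pm\mu}=U_{\pm\omega}(U_{\pm\mu}\cap M_\omega),\qquad U_{\pm\mu'}=U_{\pm\omega}(U_{\mp\mu}\cap M_\omega).$$
By Lemma \ref{iw}, $\rho_0^{U_\omega}\cong\rho_0^{U_{-\omega}}$. This representation has fixed vectors under each of the two groups $U_{\pm\mu}\cap M_\omega$. So the claim holds for $\pm\omega$ and $\pm\mu'$, and we obtain it by going round $\Pi$.

Let $Y$ be the character group of the abelian group $G_{x,r}/G_{x,r+}$, written additively. Some member of $\Omega$ shares a constituent with $\rho_0$ on $G_{x,r+}$, hence equals $\rho_0\otimes\psi_0$ for some $\psi_0\in Y$. By (F1), $N_x$ acts trivially on $Y$. Therefore
$$\Psi=\{\psi\in Y:\rho_0\otimes\psi\text{ is $N_x$-conjugate to }\rho_0\}$$
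is a subgroup. By (F2), $Y$ has a direct sum decomposition along $Z_r$ and the non-divisible roots. Let $q_\mu$ be the projection onto the summands of the roots positive on $\mu$. For $\psi\in Y$ and non-zero $\mu\in\Pi$, we show that
\begin{equation}\label{crit}
[\mu]\in D(N_x\cdot(\rho_0\otimes\psi))\iff q_\mu\psi\in\Psi.
\end{equation}

Since $\psi-q_\mu\psi$ is trivial on $U_\mu$, we may assume $\psi=q_\mu\psi$. Then the right side implies the left, by the claim. Conversely, $\psi$ is trivial on $M_\mu U_{-\mu}$, so $\rho_0\otimes\psi$ and $\rho_0$ have the same representation on their $U_{-\mu}$-fixed vectors. If the left side holds, Lemma \ref{orb} shows that the orbit of $\rho_0\otimes\psi$ contains $i(\rho_0^{U_{-\mu}})=\rho_0$. This proves (\ref{crit}).

Applying (\ref{crit}) to $\psi\in\Psi$ gives $q_\mu\Psi\subset\Psi$. Applying it to $\psi_0$ gives $q_\lambda\psi_0,q_\nu\psi_0\in\Psi$. Now let $\mu$ be a positive combination of $\lambda$ and $\nu$. A root positive on $\mu$ is positive on $\lambda$ or on $\nu$, so
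$$q_\mu=q_\mu(q_\lambda+q_\nu-q_\lambda q_\nu).$$
Hence $q_\mu\psi_0\in\Psi$, and $[\mu]\in D(\Omega)$.
\end{proof}

\begin{prop}\label{transfer}
Let $x$ be any point of a line, and $\sigma\in\Irr(M_r)$. Then $i(\sigma)\in\Irr(G_{x,r})$ is balanced at $x$ if and only if $\sigma$ is balanced.
\end{prop}
\begin{proof}
Let $\Omega$ be the orbit of $i(\sigma)$. For $s\ge r$, let $\sigma_s$ be a constituent of $\sigma|_{M_s}$, so that $i(\sigma_s)\in\Omega_s$. By descending induction it suffices to prove the following: if $\Omega_{s+}$ is balanced, then $D=D(\Omega_s)$ is opposable exactly when $D^M(\sigma_s)$ is.

By Proposition \ref{conv}, $D$ is convex, and it contains $[\pm\lambda]$. Let $[\nu]\in\Sigma_x^M$ differ from $[\pm\lambda]$, and let $\eps>0$ be small. Then $[\nu]\in D$ if and only if $[\lambda+\eps\nu]\in D$, as both are interior points of one meridian. We have $U_{\lambda+\eps\nu}=U(U_\nu\cap M)$. By Lemma \ref{orb}, the non-zero $\rho^U$ with $\rho\in\Omega_s$ are the $M_{0+}$-conjugates of $\sigma_s$. Thus $D\cap\Sigma^M_x=D^M(\sigma_s)$, and Lemma \ref{sph} applies.
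\end{proof}

\begin{cor}\label{local}
\begin{enumerate}
\item Let $x$ lie on a line, and let $\Omega$ be balanced at $x$ with $\Omega^U\ne0$. Then the $N_xU_{x,0}$-orbit containing $\Omega$ contains some $i(\sigma)$ with $\sigma$ balanced. Every non-zero $\rho^U$, for $\rho$ in this orbit, is irreducible and balanced.
\item Let $y$ be generic on a line. The balanced orbits of level $r$ at $y$ are the orbits of the $i(\sigma)$ with $\sigma\in\Irr(M_r)$ balanced.
\item Let $(y,s')$ be close enough to $(x,s)$ in $X\times\mathbb R_{\geq0}$. Then $G_{x,s+}\subset G_{y,s'+}$, and a representation of $G_{y,s'+}$ balanced at $y$ restricts to a sum of representations balanced at $x$.
\end{enumerate}
\end{cor}
\begin{proof}
For Part 1, the set $D(\Omega)$ contains an opposite of $[\lambda]$. By (F3), an element of $U_{x,0}$ moves it to $[-\lambda]$. Apply Lemma \ref{orb} with $\hat K=N_xU_{x,0}$, and then Proposition \ref{transfer}.

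For Part 2, let $\Omega$ be balanced, and suppose that $[\pm\lambda]\in D(\Omega_{s+})$. One of $U_{y,s}$ and $\bU_{y,s}$ does not jump at $s$, so one of $[\pm\lambda]$ lies in $D(\Omega_s)$. The other is its only opposite, and so lies there too. By induction $[\pm\lambda]\in D(\Omega)$. We conclude by Lemma \ref{orb} and Proposition \ref{transfer}.

In Part 3 the inclusion follows from (F2), and the case $y=x$ is clear. Otherwise $y$ is generic on a line through $x$, and $N_y\subset G_x$. Apply Part 2, then Lemma \ref{orb}(2) with $\hat K=N_y$, then Proposition \ref{transfer}.
\end{proof}

The set of balanced elements of $\Irr(N_x)$ is stable under Galois conjugation and under duality. So its projector $e_x$ is a $\Z[1/p]$-valued distribution on $N_x$, fixed by the anti-involution induced by $g\mapsto g^{-1}$. We have $ge_xg^{-1}=e_{gx}$. By Corollary \ref{local}(3),
\begin{equation}\label{semi}
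e_y=e_xe_y=e_ye_x\quad\text{for $y$ close to $x$.}
\end{equation}
Two points of a cell $C$ have the same group $N$, and are generic on a line joining them. By Corollary \ref{local}(2) they have the same projector, which we denote by $e_C$.

\subsection{Existence of balanced vectors}
\begin{prop}\label{exist}
Every $R$-representation $V$ of $G$ satisfies $V=\sum_{x\in X}e_xV$.
\end{prop}
\begin{proof}
The sum is $G$-stable. Passing to the quotient, it suffices to show that $V\neq0$ implies $e_xV\neq0$ for some $x$.

Consider the $s\geq0$ such that, for some $x$, a representation of $G_{x,s+}$ balanced at $x$ occurs in $V$. Large $s$ have this property. We may take $x$ in a fixed compact set, so by Corollary \ref{local}(3) there is a smallest such $s$. Suppose $s>0$. By (F1), no balanced representation of any $G_{y,s}$ occurs in $V$.

Choose $x$, and $\rho\in\Irr(G_{x,s})$ occurring in $V$, whose orbit $\Omega$ has $\Omega_{s+}$ balanced. As $\Omega$ is not balanced, $D(\Omega)$ is not empty. Among the lines through $x$ with $\rho^U\ne0$, choose one for which $M$ has minimal dimension. Let $\sigma\in\Irr(M_s)$ occur in $\rho^U$.

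If $\sigma$ had fixed vectors under some $U_\nu\cap M\neq1$, then $\lambda+\eps\nu$ would contradict minimality. So $D^M(\sigma)$ is the sphere of the Euclidean factor of $X_\lambda$, which is opposable. The constituents of $\sigma|_{M_{s+}}$ are balanced by Corollary \ref{local}(1). Hence $\sigma$ is balanced.

Let $y=x+\eps\lambda$. By (\ref{move}), $G_{y,s}=\bU_{x,s+}M_sU_{x,s}$. Restrict the $N_y$-orbit of $\rho$ to this group. The resulting orbit has $\sigma$ in its $U$-fixed vectors. It has $\bU$-fixed vectors by Corollary \ref{local}(1) applied to $\Omega_{s+}$. By Lemma \ref{orb} it contains $i(\sigma)$. This representation of $G_{y,s}$ occurs in $V$ and is balanced at $y$, a contradiction.
\end{proof}

\section{Intertwining and Jacquet modules}\label{S3}

\subsection{Intertwining along a geodesic}
\begin{prop}\label{rig}
Let $a\neq c$ in $X$, and let $a'\in[a,c]$ be close enough to $a$. Then
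$$e_ae_c=e_{a'}e_c,\qquad e_ce_a=e_ce_{a'}.$$
For every $b\in[a,c]$ we have $e_ae_be_c=e_ae_c$.
\end{prop}
\begin{proof}
The second identity follows from the first by the anti-involution. Together they show that $b\mapsto e_ae_be_c$ is locally constant on $[a,c]$, which gives the third.

To prove the first, take a line $x(t)=a+t\lambda$ with $x(1)=c$. Fix a representation $V$ and $v\in e_cV$. An orbit $\Omega$ \emph{meets} $v$ if $e_\Omega v\neq0$. Call $t\in[0,1]$ \emph{bad} if there is an orbit $\Omega$ of some level $r>0$ at $x(t)$ such that
$$\Omega\text{ meets }v,\qquad\Omega_{r+}\text{ is balanced},\qquad\Omega^U=0.$$
These levels $r$ are bounded, because $U_{x(t),r}\subset U_{c,r}$ fixes $v$ for large $r$.

\emph{Step 1. Let $x=x(t)$ with $t<1$, let $r\geq0$, and let $y=x(t+\eps)$ with $\eps$ small in terms of $t$ and $r$. Let $\Theta\subset\Irr(G_{y,r+})$ be an $N_y$-orbit meeting $v$. Suppose that its restriction to $G_{x,r+}$ is balanced at $x$ and has $U$-fixed vectors. Then $\Theta$ is balanced at $y$, or $t+\eps$ is bad.}

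By (F2), $G_{x,r+}=G_{y,s}$ for some $s>r$. The groups $G_{y,r'}$ with $r<r'\le s$ all have the same intersection with $M\bU$. By Corollary \ref{local}(1), $\Theta_s$ contains some $i(\sigma)$ with $\sigma$ balanced. So each $\Theta_{r'}$ has $\sigma$ in its $\bU$-fixed vectors. If $\Theta_{r'}^U\ne0$, then $\Theta_{r'}$ is balanced at $y$, by Lemma \ref{orb} and Proposition \ref{transfer}. Either this holds for every $r'$, or the largest $r'$ with $\Theta_{r'}^U=0$ shows that $t+\eps$ is bad.

\emph{Step 2. If $t<1$ is bad, so is $t+\eps$ for all small $\eps>0$.}

Take $\Omega$ of level $r$ as in the definition. Replacing it by a restriction, we may assume $\Omega_{r+}^U\neq0$. Let $\Theta$ be the restriction of $N_y\cdot\Omega$ to $G_{y,r+}=G_{x,r+}U_{x,r}$. Since $N_y=U_{x,0}N_x$, we have $\Theta^U=0$. By Corollary \ref{local}(2), $\Theta$ is not balanced at $y$. Now apply Step 1.

\emph{Step 3. No $t<1$ is bad.}

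Otherwise let $t_0\le1$ be the supremum of the bad $t<1$, and put $x=x(t_0)$. By Step 2 there are bad $t<t_0$ arbitrarily close to $t_0$. For such $t$ the point $y=x(t)$ is generic. Let $\Omega$ of level $r$ show that $t$ is bad.

By Corollary \ref{local}(2), $\Omega_{r+}$ contains some $i(\sigma)$ with $\sigma$ balanced. Hence $U_{y,r}\ne U_{y,r+}$, and $r=\alpha(y)$ for an affine root $\alpha$ increasing along the line. Only finitely many $\alpha$ can occur, so we may fix $\alpha$ and let $t$ tend to $t_0$. Put $s=\alpha(x)>r$. For $t$ close to $t_0$, (F2) gives
$$G_{x,s+}M_s\bU_{x,s}\subset G_{y,r+}\subset G_{y,r}\subset G_{x,s}.$$
All these groups are normal in $N_y=\bU_{x,0}N_x$.

Choose an $N_y$-orbit $\Theta\subset\Irr(G_{x,s})$ which restricts to $\Omega$ and meets $v$. Then $\Theta^U=0$ and $\Theta^{\bU}\neq0$. Its restriction to $G_{x,s+}$ is balanced at $x$, by Lemma \ref{orb}(2) and Proposition \ref{transfer}. An $N_x$-orbit $\Theta_1\subset\Theta$ meeting $v$ thus shows that $t_0$ is bad. By Step 2 we get $t_0=1$.

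But then $\Theta_1$ is balanced, since $v\in e_cV$. Also $\Theta_1^{\bU}\neq0$, since $\Theta=\bU_{x,0}\cdot\Theta_1$. Corollary \ref{local}(1), applied to $-\lambda$, gives $\Theta^U\neq0$. This is a contradiction.

\emph{Step 4. Conclusion.}

Let $a'=x(\eps)$, and let $\rho'\in\Irr(N_{a'})$ satisfy $e_{\rho'}e_av\ne0$. Its restriction to $N_a$ is balanced at $a$ and meets $v$. This restriction has $U$-fixed vectors, because $0$ is not bad. By Step 1 with $r=0$, and Step 3, $\rho'$ is balanced at $a'$. So $e_av=e_{a'}e_av$, which equals $e_{a'}v$ by (\ref{semi}).
\end{proof}

\subsection{Jacquet modules}
Recall that $v\in V$ has zero image in $V_U$ if and only if it is killed by averaging over some compact open subgroup of $U$.

\begin{prop}\label{inj}
Let $z$ be generic on a line $z+\mathbb R\lambda$, and let $v\in e_zV$ be non-zero and fixed by $U_{-\lambda}\cap N_z$. Then $v$ has non-zero image in $V_{U_\lambda}$.
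\end{prop}
\begin{proof}
\emph{Choice of a ray.} Let $d$ be the largest dimension of a cell $C$ with $e_Cv\neq0$. The cell of $z$ shows that $d\geq1$. If $e_yv\ne0$, then $e_{y'}v\neq0$ for all $y'\in[z,y]$, by Proposition \ref{rig}. Shrinking $C$ towards $z$, we find a cell $C_0$ of dimension $d$, with $z$ in its closure and $e_{C_0}v\ne0$.

Since $z$ is generic, (F3) shows that $C_0$ lies in an apartment of $X_\lambda$ through $z$. The closure of $C_0$ contains the cell of $z$, hence a segment of our line around $z$. So we can choose $\mu$ arbitrarily close to $\lambda$, and in general position in the direction of the affine span of $C_0$, with the following property. The ray $z+\mathbb R_{>0}\mu$ runs through cells $C_0,C_1,\dots$ of dimension $d$, and passes from each to the next through a cell of dimension $d-1$.

In the rest of the proof, $U$ and $\bU$ refer to $\mu$. We claim that for each $j$ there is $g_j\in\bU_{z,0}$ with $e_{C_j}g_jv\ne0$.

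\emph{Crossing a panel.} We take $g_0=1$ and argue by induction. Replacing $v$ by $g_jv$, we may assume $w=e_{C_j}v\neq0$. In this step we only use that $v\in e_zV$, and that $e_Cv=0$ when $\dim C>d$.

Let $x$ be the point where the ray leaves $C_j$, and put $y^\pm=x\pm\eps\mu$. The group $\bU_{x,0}$ fixes $z$ and $y^-$, and lies in $\bU_{z,0}$. By Proposition \ref{rig}, $e_{y^+}\bar uv=e_{y^+}\bar uw$ for $\bar u\in\bU_{x,0}$. So it suffices to derive a contradiction from
\begin{equation}\label{hyp}
e_{y^+}\bar uw=0\quad\text{for all }\bar u\in\bU_{x,0}.
\end{equation}
By Corollary \ref{local}(2) and Lemma \ref{orb}(2), the representations of $N_x$ occurring in $e_{y^-}V$ are $\bU_{x,0}$-conjugates of $i_{N_x}(\sigma)$ with $\sigma$ balanced. After translating $v$ by $\bU_{x,0}$, we may assume $e_\rho w\ne0$ for one such $\rho=i_{N_x}(\sigma)$.

Expand $e_{y^+}$ along the cosets of $N_x$ in $N_{y^+}$:
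$$e_{y^+}=\sum_ua_uu.$$
Here $u$ runs over representatives of $U_{x,0}/U_{x,0+}$ including $1$, and $a_u$ is a distribution on $N_x$. By Corollary \ref{local}(2) and Lemma \ref{orb}, the only balanced representation of $N_{y^+}$ containing $\rho$ is $\hat\rho=i_{N_{y^+}}(\sigma)$. The character formula for $e_{\hat\rho}$ gives
$$a_1e_\rho=\frac{\dim\hat\rho\cdot\dim\Hom_{N_x}(\rho,\hat\rho)}{[N_{y^+}:N_x]\cdot\dim\rho}\,e_\rho.$$
The scalar is a power of $p$, so $a_1w\neq0$. On the other hand, $e_{y^-}$ commutes with $N_x$, so (\ref{hyp}) gives
\begin{equation}\label{hl}
0=e_{y^-}e_{y^+}w=a_1w+\sum_{u\ne1}a_uu\,e_{u^{-1}y^-}w.
\end{equation}

We show that each term with $u\neq1$ vanishes. The element $u$ fixes the cell of $x$ pointwise and does not fix $y^-$. So $C'=u^{-1}C_j$ and $C_j$ are distinct cells of dimension $d$, with a common face of dimension $d-1$. Take an apartment containing both.
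\begin{itemize}
\item Suppose they have the same affine span. Then a direction at $x$ opposite to $[-\mu]$ points into $C'$. By (F3), $C'=\bar uC_{j+1}$ for some $\bar u\in\bU_{x,0}$. So $e_{C'}w=0$ by (\ref{hyp}).
\item Otherwise $u^{-1}y^-$ is outside the span of $C_j$. Take $y'\neq y^-$ close to $y^-$ on the segment from $y^-$ to $u^{-1}y^-$. Its cell has $C_j$ as a proper face, so $e_{y'}v=0$. By Proposition \ref{rig}, $e_{C'}w=e_{C'}e_{y^-}v=e_{C'}e_{y'}v=0$.
\end{itemize}
Thus (\ref{hl}) gives $a_1w=0$. This contradiction proves the claim.

\emph{Conclusion.} We return to the original $v$. Its orbit under $\bU_{z,0}$ is finite. So for one $g\in\bU_{z,0}$ we have $e_ygv\neq0$ at generic points $y$ arbitrarily far along the ray. When $y$ is far enough, $\bU_{y,0}$ fixes $gv$. Then $e_{U_{y,0}}gv\ne0$, by Corollary \ref{local}(2) and Lemma \ref{iw}. The groups $U_{y,0}$ exhaust $U_\mu$, so $gv$ has non-zero image in $V_{U_\mu}$.

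As $\mu$ is close to $\lambda$, we have $U_\lambda\subset U_\mu$, and $g=mg'$ with $m\in M_\lambda$ and $g'\in U_{-\lambda}\cap G_z=U_{-\lambda}\cap N_z$. So $gv=mv$, and $v$ has non-zero image in $V_{U_\lambda}$.
\end{proof}

\begin{thm}\label{bij}
Let $z$ be generic on a line, and let $e^M$ be the projector onto the balanced representations of $M_{0+}$. For every $R$-representation $V$, the map $(e_zV)^{U\cap N_z}\to e^M(V_U)$ is bijective.
\end{thm}
\begin{proof}
For generic $z$ on the line, write $U_z=U_{z,0}$ and $\bU_z=\bU_{z,0}$, and define idempotents
$$h_z=e_ze_{U_z},\qquad\bar h_z=e_ze_{\bU_z}.$$
Evaluating on each irreducible representation of $N_z$, with Lemma \ref{iw} and Corollary \ref{local}(2), we get $e^Mh_z=h_z$, $e^M\bar h_z=\bar h_z$, and
\begin{equation}\label{id}
e_{U_z}e^Me_{\bU_z}=e_{U_z}\bar h_z,\qquad e_{\bU_z}e^Me_{U_z}=e_{\bU_z}h_z.
\end{equation}
The map $e_{U_z}:\bar h_zV\to h_zV$ is bijective by Lemma \ref{iw}, and it does not change images in $V_U$. So $h_zV\to V_U$ is injective by Proposition \ref{inj}.

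An element of $e^M(V_U)$ lifts to some $v\in e^MV$. If $z'$ is generic and far in the direction $\lambda$, then $\bU_{z'}$ fixes $v$, so $e_{U_{z'}}v\in h_{z'}V$ by (\ref{id}). It remains to see that $h_zV$ and $h_{z'}V$ have the same image when $z'$ lies beyond $z$.

We have $U_z\subset U_{z'}$ and $\bU_{z'}\subset\bU_z$. For $v\in\bar h_zV$, (\ref{id}) gives $h_{z'}e_{U_z}v=e_{U_{z'}}v$. So the map $h_{z'}:h_zV\to h_{z'}V$ does not change images in $V_U$. We prove by duality that it is surjective.

First, $h_z$ is injective on $h_{z'}V$, for every $V$. Indeed, let $0\neq v\in h_{z'}V$. By Proposition \ref{inj} for $-\lambda$, it has non-zero image in $V_{\bU}$. Hence $e_{\bU_z}h_zv=e_{\bU_z}v\ne0$, by (\ref{id}).

Now suppose that $h_{z'}h_zV\neq h_{z'}V$. Both are stable under $M_{0+}$, so their $\sigma$-components differ for some balanced $\sigma$. Choose $\phi_0\in\Hom_\Z(V,\mathbb Q/\Z)$ vanishing on the first of these components and not on the second. Then $\phi=\phi_0\circ e_\sigma h_{z'}$ is non-zero. It factors through the $i_{N_{z'}}(\sigma)$-component, so it lies in the smooth part $V^\vee$ of $\Hom_\Z(V,\mathbb Q/\Z)$. Since $h_z$ and $h_{z'}$ are fixed by the anti-involution, $\phi\in h_{z'}V^\vee$ and $h_z\phi=0$. This contradicts injectivity for $V^\vee$.
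\end{proof}

This proves Theorem \ref{jac}(1). Indeed, write $P=M_\lambda U_\lambda$, take a line of direction $\lambda$ in $X_\lambda$ lying over $y$, and choose $z$ generic on it.

\section{Cuspidal types and second adjointness}\label{S4}

\subsection{Exhaustion and unicity}
\begin{lem}\label{ind}
Let $(G_x,W)$ be an extended cuspidal $R$-type at $x$, and $V=\ind_{G_x}^GW$. Then $V$ is cuspidal. We have $e_{gx}V=gW$ for $g\in G$, and $e_yV=0$ for $y\notin Gx$.
\end{lem}
\begin{proof}
For a unipotent radical $U\neq1$, the module $V_U$ is the direct sum of the $(gW)_{U\cap G_{gx}}$ over $g\in U\backslash G/G_x$. Coinvariants and invariants agree for pro-$p$ groups, so $V_U=0$.

Let $x'=x+\eps\lambda$. By Corollary \ref{local}(2) and Lemma \ref{iw}, the $N_{x'}$-module $e_{x'}W$ is generated by its fixed vectors under $U_\lambda\cap N_{x'}=U_\lambda\cap G_x$. So it is zero. For any $y\ne x$, take $x'\in[x,y]$ close to $x$. Proposition \ref{rig} gives $e_yW=e_ye_xW=e_ye_{x'}W=0$ inside $V$. Translating by $G$ gives the result.
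\end{proof}

\begin{proof}[Proof of Theorem \ref{exh}]
Let $V$ be cuspidal. A point $z$ in a cell of positive dimension is generic on some line. By Theorem \ref{bij}, $(e_zV)^{U\cap N_z}=0$, and so $e_zV=0$ by Lemma \ref{iw}.

For $x\neq y$ we have $e_xe_y=e_{x'}e_y$, with $x'$ in a cell of positive dimension. So the $e_x$ act on $V$ as mutually orthogonal idempotents. By Proposition \ref{exist}, $V=\bigoplus_xe_xV$. The group $G$ permutes the summands, whence $V\cong\bigoplus_{x\in X_0}\ind_{G_x}^G(e_xV)$.

The module $(e_xV)_{U\cap G_x}$ is a direct summand of $V_U=0$. So $(G_x,e_xV)$ is an extended cuspidal $R$-type. By Lemma \ref{ind}, the functor $V\mapsto(e_xV)_{x\in X_0}$ is a quasi-inverse of compact induction. Both categories are closed under subrepresentations, so irreducible objects correspond. Finally, by Lemma \ref{ind}, a non-zero extended type at $x$ forces $x\in GX_0$.
\end{proof}

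\begin{proof}[Proof of Theorem \ref{uni}]
Put $W=\ind_{H_2}^{G_{x_2}}W_2$. Its restriction to the normal subgroup $H_2$ is a direct sum of $G_{x_2}$-conjugates of $W_2$. So it is an extended cuspidal $R$-type.

The projector $e_{x_1}$ is exact, commutes with $H_1$, and is the identity on $W_1$. Hence $W_1$ is a subquotient of $e_{x_1}\ind_{G_{x_2}}^GW$. By Lemma \ref{ind}, $x_1=gx_2$ for some $g$, and $W_1$ is a subquotient of $gW$. Therefore $(H_1,W_1)$ is conjugate to $(H_2,W_2)$.

For the second assertion, write $V=\ind_{G_x}^GW$ with $W$ irreducible. By Lemma \ref{ind}, each pair in question is conjugate to a pair $(x,\rho)$ with $\rho\subset W$. The $G_x$-translates of one such $\rho$ span $W$, so any other is isomorphic to one of them.
\end{proof}

\begin{rem}
The hypothesis on $R$ cannot be dropped. Over a field of characteristic $p$, a non-zero finite-dimensional representation has non-zero coinvariants under every pro-$p$ subgroup. If $G$ has a proper parabolic subgroup, the compact induction of such a representation from an open, compact modulo centre subgroup is therefore never cuspidal.
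\end{rem}

\subsection{Second adjointness}\label{S42}
\begin{proof}[Proof of Theorem \ref{jac}(2)]
Let
$$\hat V=\Hom_G(C_c^\infty(G,R),V)=\varprojlim_Ke_KV,$$
where $K$ runs over the open pro-$p$ subgroups. We give $\hat V$ the inverse limit topology. It contains $V$, and compactly supported distributions act on it continuously.

Integration over $P$ identifies the $P$-coinvariants of $C_c^\infty(G,R)\otimes W$ with $\Ind_P^G(\delta W)$. This holds over $R$, because $P$ has an $R$-valued Haar measure and $G\to G/P$ has a continuous section. Hence
$$\Hom_G(\Ind_P^G(\delta W),V)\cong\Hom_P(W,\hat V)=\Hom_M(W,Q),$$
where $Q\subset\hat V$ consists of the $U$-fixed vectors which are smooth for $M$.

The extension splits over an open subgroup, and the splitting agrees near $1$ with the liftings of $U$ and $\bU$. So $G$ has arbitrarily small decomposed subgroups $K$. For $\xi\in Q$ and $K$ small, $e_{K\cap\bU}\xi=e_K\xi\in V$. It follows that $e_B\xi\in V$ for every compact open subgroup $B\subset\bU$. Its class in $V_{\bU}$ is independent of $B$. We obtain a natural $M$-equivariant map $Q\to V_{\bU}$, and we must show that it is bijective.

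Apply Proposition \ref{exist}, for the covering group $M$, to its kernel and cokernel. It thus suffices to prove that $e^MQ\to e^M(V_{\bU})$ is bijective for each $e^M=e^M_y$. Take a line over $y$, and keep the notation of the proof of Theorem \ref{bij}. That theorem for $-\lambda$ says that $\bar h_zV\to e^M(V_{\bU})$ is bijective for every generic $z$. We let $z$ tend to infinity in the direction $\lambda$, so that $\bU_z$ shrinks to $1$ and $U_z$ exhausts $U$.

Let $\xi\in e^MQ$. By (\ref{id}), the vector $e_{\bU_z}\xi=e_{\bU_z}e^Me_{U_z}\xi$ lies in $\bar h_zV$. If $\xi$ has zero class, all these vectors vanish. They tend to $\xi$, so $\xi=0$.

Conversely, let $w\in e^M(V_{\bU})$, and let $v_z\in\bar h_zV$ be its lift. By Lemma \ref{iw}, $v_z=e_{\bU_z}w_z$ with $w_z\in h_zV$. For $z'$ beyond $z$, the vector $e_{\bU_z}v_{z'}=e_{\bU_z}w_{z'}$ lies in $\bar h_zV$ by (\ref{id}). It has class $w$, so it equals $v_z$.

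Hence, for each $K$, the vector $e_Kv_z$ is eventually constant and equal to $e_Kw_z$. So $v_z$ and $w_z$ have a common limit $\xi\in e^M\hat V$, with $e_{\bU_z}\xi=v_z$. It is fixed by $U$, since $w_z$ is fixed by $U_z$. The stabiliser of $w$ in $M_{0+}$ fixes every $v_z$ by uniqueness, and so fixes $\xi$. Thus $\xi\in e^MQ$, and its class is $w$.
\end{proof}

\end{document}
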